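\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hc}[1]{\mathcal{H}^{#1}_\infty}
\newcommand{\BMO}{\mathrm{BMO}}

\begin{document}

\title[The $d^k$ spaces and mean oscillation]{On the exact position of the $d^k$ spaces in the scale of BMO spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Butaev's spaces $d^k(\R^n)$, $1\le k\le n-1$, lie between $W^{1,n}$ and $bmo$. We strengthen the embedding $d^k\subset bmo$ to a characterization of $d^k$, and we find all inclusions between $d^k$ and the spaces $bmo^\beta$ of bounded $\beta$-dimensional mean oscillation: $bmo^{n-k}\subset d^k\subset bmo^n=bmo$, and neither index can be improved. The same holds for Van Schaftingen's spaces $D_k$, which solves a problem of Chen and Spector. The main step is an atomic decomposition of closed $L^1$ forms of every such degree. It also gives Sobolev--Morrey embeddings and trace inequalities in their optimal ranges.
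\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$. For $u\in L^1_{loc}(\R^n)$ and an axis-parallel cube $Q$ of side $\ell(Q)$, write $u_Q$ for the mean of $u$ on $Q$. The space $\BMO$ of John and Nirenberg and its local version $bmo$, due to Goldberg \cite{Go}, are given by
\begin{align*}
\|u\|_{\BMO}&=\sup_Q\frac1{|Q|}\int_Q|u-u_Q|,\\
\|u\|_{bmo}&=\sup_{\ell(Q)\le1}\frac1{|Q|}\int_Q|u-u_Q|+\sup_{\ell(Q)\ge1}\frac1{|Q|}\int_Q|u|.
\end{align*}
Functions in the critical Sobolev space $W^{1,n}$ belong to $bmo$ but may be unbounded. Bourgain and Brezis \cite{BB} (see also \cite{VS1}) discovered that they nevertheless act boundedly on closed $L^1$ forms. This led Van Schaftingen \cite{VS2} to the spaces $D_k$, and Butaev \cite{Bu} to their non-homogeneous versions $d^k$.

\begin{definition}\label{def_dk}
Let $\D^k(\R^n)$ be the class of $k$-forms $\Phi=\sum_{|I|=k}\phi_I\,dx^I$ with smooth compactly supported components, and let $\|\Phi\|_{\Upsilon^1_k}=\|\Phi\|_1+\|d\Phi\|_1$. The spaces $D_k$ and $d^k$ consist of the distributions $u$ for which, respectively,
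\begin{align*}
\|u\|_{D_k}&=\sup\{|u(\phi_I)|:\ \Phi\in\D^k(\R^n),\ d\Phi=0,\ \|\Phi\|_1\le1,\ |I|=k\},\\
\|u\|_{d^k}&=\sup\{|u(\phi_I)|:\ \Phi\in\D^k(\R^n),\ \|\Phi\|_{\Upsilon^1_k}\le1,\ |I|=k\}
\end{align*}
is finite.
\end{definition}

The main theorem of \cite{Bu} is the inequality
\begin{equation}\label{butaev}
\|u\|_{bmo}\le C\|u\|_{d^k},
\end{equation}
which completes the chain $W^{1,n}\subset d^{n-1}\subset\dots\subset d^1\subset bmo$. Its homogeneous model, $D_k\subset\BMO$, is in \cite{VS2}.

A second scale between $W^{1,n}$ and $\BMO$ was introduced by Chen and Spector \cite{CS}. It is built on the Hausdorff content and the associated Choquet integral,
\begin{gather*}
\Hc\beta(E)=\inf\Big\{\sum_i r_i^\beta:E\subset\bigcup_iB(x_i,r_i)\Big\},\\
\int_E|f|\,d\Hc\beta=\int_0^\infty\Hc\beta(E\cap\{|f|>t\})\,dt.
\end{gather*}
A function is $\Hc\beta$-quasicontinuous if there are open sets of arbitrarily small content such that its restrictions to their complements are continuous.

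\begin{definition}
Let $0<\beta\le n$. For a ball $B$ of radius $r(B)$ put
\[
\operatorname{osc}_\beta(u,B)=\inf_{c\in\R}\frac1{r(B)^\beta}\int_B|u-c|\,d\Hc\beta.
\]
The space $\BMO^\beta$ of \cite{CS} and its local version $bmo^\beta$ consist of the $\Hc\beta$-quasicontinuous functions for which, respectively,
\begin{align*}
\|u\|_{\BMO^\beta}&=\sup_B\operatorname{osc}_\beta(u,B),\\
\|u\|_{bmo^\beta}&=\sup_{r(B)\le1}\operatorname{osc}_\beta(u,B)+\sup_{r(B)=1}\int_B|u|\,d\Hc\beta
\end{align*}
is finite. (Cubes, which are used in \cite{CS}, give equivalent quantities.)
\end{definition}

The spaces $\BMO^\beta$ increase with $\beta$ and all contain $W^{1,n}$, see \cite{CS}. Since $\Hc n$ is a multiple of Lebesgue outer measure, $\BMO^n=\BMO$ and $bmo^n=bmo$. Chen and Spector \cite[Section 1]{CS} posed the problem of comparing their scale with that of Van Schaftingen. In Section 3 we solve it, and obtain a sharp two-sided form of \eqref{butaev}.

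\begin{theorem}\label{main_thm}
Let $1\le k\le n-1$. There is $C=C(n)$ such that
\[
C^{-1}\|u\|_{bmo}\le\|u\|_{d^k}\le C\|u\|_{bmo^{n-k}}.
\]
Moreover, for $0<\beta\le n$,
\begin{enumerate}
\item[(i)] $bmo^\beta\subset d^k$ if and only if $\beta\le n-k$;
\item[(ii)] $d^k\subset bmo^\beta$ if and only if $\beta=n$.
\end{enumerate}
The same statements hold for $\BMO$, $\BMO^\beta$ and $D_k$.
\end{theorem}

We also identify what has to be added to the left side of \eqref{butaev} to make it an equivalence.

\begin{definition}\label{def_atom}
An \emph{atom} on a ball $B$ of radius $r$ is a closed $k$-form $A=\sum_I a_I\,dx^I$ with $L^1$ components which vanishes outside $B$ and satisfies
\[
\int_{B(x,s)}|A|\le (s/r)^{n-k}\qquad\text{for all }x\in\R^n,\ s>0.
\]
For a distribution $u$ and $0<R\le\infty$, we denote by $[u]_{k,R}$ the supremum of $|u(a_I)|$ over all $I$ and all smooth atoms on balls of radius at most $R$.
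\end{definition}

\begin{theorem}\label{thm_char}
Let $1\le k\le n-1$. With constants depending only on $n$,
\[
\|u\|_{d^k}\approx\|u\|_{bmo}+[u]_{k,1},\qquad \|u\|_{D_k}\approx[u]_{k,\infty}.
\]
\end{theorem}

Both theorems rest on the following decomposition.

\begin{theorem}\label{thm_atoms}
Let $1\le k\le n-1$. There is $C_0=C_0(n)\ge1$ such that every closed $k$-form $\Phi$ with components in $L^1(\R^n)$ is the sum of an $L^1$-convergent series
\[
\Phi=\sum_jc_jA_j,\qquad c_j\ge0,\qquad\sum_jc_j\le C_0\|\Phi\|_1,
\]
where the $A_j$ are atoms. If $\Phi$ vanishes outside a ball $B$, the balls of the atoms can be taken inside $C_0B$.
\end{theorem}

The closest earlier results concern the two extreme degrees. For $k=n-1$, Hernandez and Spector \cite{HS} used Smirnov's theorem \cite{Sm} and a surgery on curves to write divergence-free measures as weak limits of sums of loops with linear growth; see also \cite{CGHS,GHS}. The inclusion $\BMO^1\subset D_{n-1}$ can be derived from their result. For $k=1$, Spector, Stockdale and Stolyarov \cite{SSS} obtained a decomposition from the coarea formula, with a weaker size condition stated in terms of the heat extension. Neither tool reaches the dimension $n-k$ when $2\le k\le n-2$, and we know of no earlier decomposition with this growth exponent in those degrees. Theorem \ref{thm_atoms} answers, for the exterior derivative, a question from \cite{SSS} about the dimension stable spaces of \cite{SS}; see Remark \ref{rem_DS}.

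Our proof repeatedly mollifies $\Phi$ near a set where it is concentrated. The level of concentration is chosen so that the drop of the $L^1$ norm pays for the atoms that are removed. Decomposing a cycle by successive mass-reducing modifications is an idea found in the work of Wenger \cite{We}, following Gromov, and of Young \cite{Yo}. Increments of the $L^1$ norm play a related role in \cite{ASW,St}.

We give two applications. For an integer $l\ge1$ and $1\le p<\infty$, let $X^{l,p}$ be the Sobolev--Morrey space with the norm
\[
\|u\|_{X^{l,p}}=\sup_{r(B)=1}\int_B|u|+\sup_{r(B)\le2}\ \sum_{i=1}^l r(B)^{i-n/p}\|\nabla^iu\|_{L^p(B)}.
\]
All these spaces embed into $bmo$ by the Poincar\'e inequality, and $W^{1,n}\subset X^{1,p}$ for $p\le n$.

\begin{theorem}\label{thm_morrey}
Let $1\le k\le n-1$. Then $X^{l,p}$ is continuously embedded into $d^k$ if and only if $lp>k$ or $(l,p)=(k,1)$.
\end{theorem}

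The second application concerns the Riesz potential $I_\alpha f=|x|^{\alpha-n}*f$.

\begin{theorem}\label{thm_trace}
Let $1\le k\le n-1$ and $0<\alpha<n$. There is a constant $C$ such that
\begin{equation}\label{trace}
\int|I_\alpha\Phi|\,d\nu\le C\|\Phi\|_1\ \sup_{x,r}\frac{\nu(B(x,r))}{r^{n-\alpha}}
\end{equation}
for all closed $\Phi\in\D^k(\R^n)$ and all Radon measures $\nu\ge0$ if and only if $\alpha>k$.
\end{theorem}

The range $\alpha>n-1$ is due to Rai\c t\u a, Spector and Stolyarov \cite{RSS}, and the inequality for $k=1$ can be found in \cite{SSS}.

Section 3 also shows that $D_k$ and $d^k$ are not stable under $u\mapsto|u|$ and have no $\BMO$ traces on $(n-k)$-planes (Example \ref{ex_lac}). For $D_k$, both questions are listed as open in \cite{CS}. In Section 4 we pass to domains and manifolds. In particular, we show that the embedding $d^k(\Omega)\subset bmo_r(\Omega)$, proved in \cite{Bu} for bounded Lipschitz domains, holds on every open set with a constant depending only on $n$.

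\section{Preliminaries}

From now on $1\le k\le n-1$ and
\[
m=n-k\ge1.
\]
Functions are real-valued, balls are open, and $tB$ is the concentric dilate of $B$. We write $|\Phi|=\sum_I|\phi_I|$, and closedness is understood in the sense of distributions. The letter $C$ denotes constants that depend only on $n$ and on the exponents $\alpha,\beta,l,p$ when these are present. Taking exterior products with $dx^j$ shows that $\|u\|_{d^k}$ and $\|u\|_{D_k}$ are non-decreasing in $k$ (see \cite{Bu,VS2}). Clearly $\|u\|_{D_k}\le\|u\|_{d^k}$.

\subsection{Hausdorff content and $bmo$}
If a measure $\nu\ge0$ satisfies $\nu(B(x,s))\le Ks^\beta$ for all $x$ and $s$, then $\nu\le K\Hc\beta$, and hence
\begin{equation}\label{frostman}
\int_B|f|\,d\nu\le K\int_B|f|\,d\Hc\beta.
\end{equation}
Normalized Lebesgue measure on $B$ is such a measure, with $K=r(B)^{-\beta}$. Therefore
\begin{equation}\label{bmo_beta}
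\|u\|_{bmo}\le C\|u\|_{bmo^\beta}.
\end{equation}
Comparing the means of $u$ on concentric balls gives the standard bound
\begin{equation}\label{log}
t^{-n}\int_{B(x,t)}|u|\le C\log(2/t)\,\|u\|_{bmo},\qquad0<t\le1.
\end{equation}

\subsection{Closed forms}
The components of a compactly supported closed $k$-form have integral zero. Indeed, $\int\phi_I=\pm\int\Phi\wedge dx^J$, where $J$ is the complement of $I$, and $dx^J$ is exact because $m\ge1$.

The next lemma is a quantitative form of the projection argument which shows that normal $m$-currents do not charge sets of zero $m$-dimensional measure; compare \cite[4.1.18--4.1.21]{Fe}.

\begin{lem}\label{lem_proj}
Let $\Phi\in L^1$ be a closed $k$-form, let $B$ be a ball of radius $r$, and let $\psi\in\D(B)$ satisfy $|\psi|+r|\nabla\psi|\le1$. If $E$ is open and $\Hc m(E\cap B)\le(\kappa r)^m$, then for every $I$
\[
\Big|\int\psi\phi_I\Big|\le\int_{B\setminus E}|\Phi|+C\kappa\int_B|\Phi|.
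\]
\end{lem}

\begin{proof}
Let $y=(x_j)_{j\notin I}\in\R^m$, and let $f(y)$ be the integral of $\psi\phi_I$ in the variables $x_i$, $i\in I$. For $j\notin I$, the equation $d\Phi=0$ gives $\partial_j\phi_I=\sum_{i\in I}\pm\partial_i\phi_{I_{ij}}$, where $I_{ij}=(I\cup\{j\})\setminus\{i\}$. Testing this identity against $\psi(x)g(y)$, with $g\in\D(\R^m)$, we get
\[
\int f\,\partial_jg\,dy=\int g(y)\Big(-\phi_I\,\partial_j\psi+\sum_{i\in I}\pm\phi_{I_{ij}}\partial_i\psi\Big)dx.
\]
Thus $f\in W^{1,1}(\R^m)$, and the Gagliardo--Nirenberg inequality yields
\[
\|f\|_{m/(m-1)}\le C\|\nabla f\|_1\le\frac Cr\int_B|\Phi|,
\]
with the $L^\infty$ norm on the left if $m=1$. Let $P\subset\R^m$ be the projection of $E\cap B$. Then $|P|\le C(\kappa r)^m$, so $\int_P|f|\le C\kappa\int_B|\Phi|$ by H\"older's inequality. The fibres over $\R^m\setminus P$ miss $E\cap B$, so $\int_{\R^m\setminus P}|f|\le\int_{B\setminus E}|\Phi|$.
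\end{proof}

\subsection{Mollification with a variable radius}
We use a smoothing operator of de Rham type. Fix $\eta\in\D(B(0,1))$ with $\eta\ge0$ and $\int\eta=1$. A \emph{radius function} is a $\frac12$-Lipschitz function $\rho:\R^n\to[0,\infty)$. For $|z|<1$, the map $F_z(x)=x+\rho(x)z$ is a bi-Lipschitz homeomorphism of $\R^n$ with Jacobian $1+z\cdot\nabla\rho\ge\frac12$. Hence, for $h\ge0$,
\begin{equation}\label{change}
\int_Eh(F_z(x))\,dx\le2\int_{F_z(E)}h.
\end{equation}
Put $S_\rho\Phi=\int\eta(z)F_z^*\Phi\,dz$. In terms of the interior product $\iota_z$,
\begin{equation}\label{S}
S_\rho\Phi(x)=\int\eta(z)\big[\Phi(x+\rho(x)z)+d\rho(x)\wedge\iota_z\Phi(x+\rho(x)z)\big]dz.
\end{equation}
Note that $S_0$ is the identity, and that $S_\varepsilon$ is an ordinary mollification when $\varepsilon>0$ is a constant.

\begin{lem}\label{lem_S}
Let $\rho,\rho'$ be radius functions and let $\Phi\in L^1$.
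\begin{enumerate}
\item[(a)] $\int_E|S_\rho\Phi|\le C\sup_{|z|<1}\int_{F_z(E)}|\Phi|$ for every Borel set $E$.
\item[(b)] If $\Phi$ is closed, so is $S_\rho\Phi$.
\item[(c)] $S_\rho\Phi=S_{\rho'}\Phi$ almost everywhere on $\{\rho=\rho'\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from \eqref{change} and \eqref{S}. Part (b) is clear when $\rho$ and $\Phi$ are smooth. It extends to any $\rho$, because the mollifications of $\rho$ converge uniformly and their gradients converge boundedly almost everywhere. It then extends to any closed $\Phi\in L^1$ by mollifying $\Phi$ and using (a). Part (c) holds because $d\rho=d\rho'$ almost everywhere on $\{\rho=\rho'\}$.
\end{proof}

\section{$d^k$ spaces on $\R^n$}

\subsection{Atomic decomposition of closed forms}
Let $\Phi\in L^1$ be a closed $k$-form, let $\mu=|\Phi|\,dx$, and put
\[
\theta(\Phi)=\sup_{x,r}r^{-m}\mu(B(x,r)).
\]
Thus an atom on a ball of radius $r$ has $\theta(A)\le r^{-m}$ and $\|A\|_1\le1$.

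For $\lambda>0$, call a ball $B$ \emph{$\lambda$-heavy} if $\mu(B)>\lambda r(B)^m$, and let $E_\lambda$ be the union of all $\lambda$-heavy balls. These balls have radii less than $(\|\Phi\|_1/\lambda)^{1/m}$. Call a radius function $\rho$ \emph{$\lambda$-adapted} if
\[
\mu(B(x,r))\le\lambda r^m\qquad\text{whenever }r>2\rho(x).
\]
Any larger radius function is then $\lambda$-adapted too.

We need two lemmas. The first says that an adapted mollification removes all concentration above the level $\lambda$, up to a constant factor.

\begin{lem}\label{lem_growth}
There is $C_1=C_1(n)$ such that $\theta(S_\rho\Phi)\le C_1\lambda$ whenever $\rho$ is $\lambda$-adapted.
\end{lem}

\begin{proof}
Let $B=B(y,s)$. If $s\ge\rho(y)$, then $F_z(B)\subset B(y,3s)$ and $3s>2\rho(y)$. So Lemma \ref{lem_S}(a) gives $\int_B|S_\rho\Phi|\le C\lambda s^m$.

If $s<\rho(y)$, then $\rho>s/2$ on $B$. By \eqref{S}, for almost every $x\in B$,
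\[
|S_\rho\Phi(x)|\le C\rho(x)^{-n}\mu(B(x,3\rho(x)))\le C\lambda\rho(x)^{m-n}\le C\lambda s^{m-n}.
\]
Integrating over $B$ gives the same bound.
\end{proof}

The second lemma says that mass concentrated far above the level $\lambda$ is almost entirely cancelled.

\begin{lem}\label{lem_cancel}
There is $C_2=C_2(n)$ such that, if $\rho$ is $\lambda$-adapted, $U=\{\rho>0\}$ and $L\ge3^m$, then
\[
\int_U|S_\rho\Phi|\le C_2\big(\mu(U\setminus E_{L\lambda})+L^{-1/m}\mu(U)\big).
\]
\end{lem}

\begin{proof}
Let $x\in U$ be a point of differentiability of $\rho$, and put $r=\rho(x)$, $B=B(x,r)$. Let $B'$ be an $L\lambda$-heavy ball of radius $s$ that meets $B$. If $s\ge r$, then $B'\subset B(x,3s)$ and $\mu(B')\le3^m\lambda s^m$, which is impossible. So $s<r$ and $B'\subset B(x,3r)$.

By the Vitali covering lemma, $E_{L\lambda}\cap B\subset\bigcup_i5B_i'$ for some disjoint balls $B'_i$ of this kind. Hence
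\[
\Hc m(E_{L\lambda}\cap B)\le5^m\sum_ir(B_i')^m\le\frac{5^m\mu(B(x,3r))}{L\lambda}\le\frac{(15r)^m}L.
\]
By \eqref{S}, each component of $S_\rho\Phi(x)$ is a linear combination, with bounded coefficients, of the numbers
\[
r^{-n}\int\psi\Big(\frac{y-x}r\Big)\phi_I(y)\,dy,\qquad\text{where }\psi(z)=\eta(z)\text{ or }\psi(z)=z_i\eta(z).
\]
Let $h=(\mathbf 1_{\R^n\setminus E_{L\lambda}}+L^{-1/m})|\Phi|$. Lemma \ref{lem_proj} with $\kappa=15L^{-1/m}$ gives
\[
|S_\rho\Phi(x)|\le Cr^{-n}\int_Bh=C\int_{|z|<1}h(F_z(x))\,dz.
\]
Since $\rho(F_z(x))\ge\rho(x)/2$, we have $F_z(U)\subset U$. It remains to integrate over $U$ and use \eqref{change}.
\end{proof}

The following proposition is the main step.

\begin{prop}\label{prop_step}
Let $\Phi\in L^1$ be a non-zero closed $k$-form with $\theta(\Phi)<\infty$. There exist $\lambda>0$, a closed form $\Phi'\in L^1$, atoms $A_i$ and numbers $c_i\ge0$ such that $\Phi=\Phi'+\sum_ic_iA_i$ and
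\begin{enumerate}
\item[(a)] $\sum_ic_i\le C(\|\Phi\|_1-\|\Phi'\|_1)$;
\item[(b)] $\theta(\Phi')\le C_1\lambda\le\theta(\Phi)/2$;
\item[(c)] the ball of each $A_i$ meets $\operatorname{supp}\Phi$ and has radius at most $5(\|\Phi\|_1/\lambda)^{1/m}$;
\item[(d)] if $\Phi$ vanishes outside a ball of radius $R$, then $\|\Phi\|_1/\lambda\le CR^m$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\varepsilon=1/(4C_2)$ and $L=\max\{3^m,2C_1,\varepsilon^{-m}\}$, and define $\delta>0$ by $(2\cdot5^mL)^\delta=1+\varepsilon$. These numbers depend only on $n$ and $k$.

\emph{Step 1: choice of the level.} The function $Y(s)=\mu(E_s)$ is at most $\|\Phi\|_1$, and it is positive exactly when $s<\theta(\Phi)$. So $\sup_{s>0}s^\delta Y(s)$ is positive and finite, and there is $t\in(0,\theta(\Phi))$ such that
\begin{equation}\label{level}
Y(s)\le(2t/s)^\delta\,Y(t)\qquad\text{for all }s>0.
\end{equation}
Put $\lambda=t/L$ and $\lambda_j=2^j\lambda$. Then $C_1\lambda\le\theta(\Phi)/2$.

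Suppose that $\Phi$ vanishes outside a ball of radius $R$. If $s<\|\Phi\|_1R^{-m}$, this ball is $s$-heavy, so $Y(s)=\|\Phi\|_1\ge Y(t)$, and \eqref{level} forces $s\le2t=2L\lambda$. This proves (d).

\emph{Step 2: the radius functions.} Choose $N$ with $\lambda_N\ge\theta(\Phi)$. For $0\le j<N$, the Vitali lemma gives disjoint $\lambda_j$-heavy balls $B_{j,i}=B(x_{j,i},r_{j,i})$, $i=1,2,\dots$, such that every $\lambda_j$-heavy ball lies in some $5B_{j,i}$. The family may be finite or empty. Define radius functions
\[
\tau_{j,i}(x)=\tfrac12(5r_{j,i}-|x-x_{j,i}|)_+,\qquad \rho_N=0,\qquad\rho_j=\max\{\rho_{j+1},\sup_i\tau_{j,i}\}.
\]
If $B(x,r)\subset5B_{j,i}$, then $r\le2\tau_{j,i}(x)$. Hence $\rho_j$ is $\lambda_j$-adapted for $j<N$. This is also true for $j=N$, since there are no $\lambda_N$-heavy balls. Put
\[
\Phi'=S_{\rho_0}\Phi.
\]
This form is closed, and Lemma \ref{lem_growth} completes the proof of (b).

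\emph{Step 3: the norm drops.} Let $U=\{\rho_0>0\}=\bigcup_{j,i}5B_{j,i}$. Each $5B_{j,i}$ is $5^{-m}\lambda$-heavy, so
\[
E_t\subset E_\lambda\subset U\subset E_{5^{-m}\lambda}.
\]
By \eqref{level} and the choice of $\delta$, we have $Y(t)\le\mu(U)\le(1+\varepsilon)Y(t)$. Therefore $\mu(U\setminus E_t)\le\varepsilon\mu(U)$. As $t=L\lambda$, Lemma \ref{lem_cancel} gives
\[
\int_U|\Phi'|\le2C_2\varepsilon\,\mu(U)=\tfrac12\mu(U).
\]
Outside $U$ we have $\Phi'=\Phi$ by Lemma \ref{lem_S}(c). Thus
\begin{equation}\label{drop}
\|\Phi\|_1-\|\Phi'\|_1\ge\tfrac12\mu(U)\ge\tfrac12Y(t).
\end{equation}

\emph{Step 4: the atoms.} We take differences between consecutive levels, as in the atomic decomposition of Hardy spaces \cite{La}, adding one ball at a time. For $0\le j<N$ and $i\ge1$ let
\[
\rho_{j,0}=\rho_{j+1},\qquad\rho_{j,i}=\max\{\rho_{j,i-1},\tau_{j,i}\},\qquad G_{j,i}=S_{\rho_{j,i-1}}\Phi-S_{\rho_{j,i}}\Phi.
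\]
By Lemma \ref{lem_S}, the form $G_{j,i}$ is closed and vanishes outside $5B_{j,i}$. All the $\rho_{j,i}$ are $\lambda_{j+1}$-adapted, so $\theta(G_{j,i})\le4C_1\lambda_j$ by Lemma \ref{lem_growth}. Hence $G_{j,i}=c_{j,i}A_{j,i}$, where $A_{j,i}$ is an atom on $5B_{j,i}$ and
\[
c_{j,i}=4C_1\lambda_j(5r_{j,i})^m\le C\mu(B_{j,i}).
\]
These balls satisfy (c). For fixed $j$ the $B_{j,i}$ are disjoint subsets of $E_{\lambda_j}$, so \eqref{level} gives
\[
\sum_{j,i}c_{j,i}\le C\sum_{j\ge0}Y(\lambda_j)\le C(2L)^\delta\sum_{j\ge0}2^{-j\delta}\,Y(t)\le CY(t).
\]
Together with \eqref{drop}, this proves (a).

In particular $\sum_iG_{j,i}$ converges in $L^1$. Its $i$-th partial sum is $S_{\rho_{j+1}}\Phi-S_{\rho_{j,i}}\Phi$, and $\rho_{j,i}=\rho_j$ outside $\bigcup_{i'>i}5B_{j,i'}$. The Lebesgue measure of this union tends to zero, since $\sum_ir_{j,i}^m<\infty$. By Lemma \ref{lem_S}(c),
\[
\sum_iG_{j,i}=S_{\rho_{j+1}}\Phi-S_{\rho_j}\Phi.
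\]
Summing over $j$, we obtain $\sum_{j,i}G_{j,i}=\Phi-\Phi'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_atoms}]
Assume first that $\Phi$ is bounded, so that $\theta(\Phi)<\infty$. Starting from $\Phi_0=\Phi$, apply Proposition \ref{prop_step} repeatedly and put $\Phi_{j+1}=\Phi_j'$, stopping if this form is zero. The bounds (a) telescope, so the sum of all the coefficients is at most $C\|\Phi\|_1$. By (b), $\theta(\Phi_j)\to0$, hence $\Phi_j\to0$ in $L^1_{loc}$. So the series of all the atoms converges in $L^1$, and its sum is $\Phi$.

Suppose in addition that $\Phi$ vanishes outside a ball $B$ of radius $R$. In this case we stop the iteration early. Let $\lambda^{(j)}$ be the level given by the proposition for $\Phi_j$, and let $s_j=(\|\Phi\|_1/\lambda^{(j)})^{1/m}$. By (b),
\[
C_1\lambda^{(j+1)}\le\theta(\Phi_{j+1})/2\le C_1\lambda^{(j)}/2,
\]
so $s_{j+1}\ge2^{1/m}s_j$. Let $J$ be the first index for which $\Phi_J=0$ or $s_J\ge R$. Then $\sum_{j<J}s_j\le CR$.

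Since $\|\Phi_j\|_1\le\|\Phi\|_1$, part (c) shows that the balls of step $j$ and the support of $\Phi_{j+1}$ lie within distance $10s_j$ of $\operatorname{supp}\Phi_j$. Therefore $\operatorname{supp}\Phi_J$ and the balls of all steps $j<J$ lie in $CB$. If $\Phi_J=0$, we are done. Otherwise we perform step $J$. By (c) and (d) applied to $\Phi_J$, its balls and the support of $\Phi_{J+1}$ lie in $C'B$, with $C'=C'(n)$. Moreover,
\[
\theta(\Phi_{J+1})\le C_1\lambda^{(J)}\le C_1\|\Phi\|_1R^{-m}.
\]
So $\Phi_{J+1}$ is itself $C\|\Phi\|_1$ times an atom on $C'B$.

Finally, let $\Phi\in L^1$ be any closed form. If $\varepsilon_j\to0$ fast enough, then
\[
\Phi=S_{\varepsilon_0}\Phi+\sum_{j\ge0}(S_{\varepsilon_{j+1}}\Phi-S_{\varepsilon_j}\Phi)
\]
is a sum of bounded closed forms whose $L^1$ norms add up to at most $2\|\Phi\|_1$. If $\Phi$ vanishes outside $B$, we can arrange that they vanish outside $2B$. It remains to decompose each of them.
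\end{proof}

The theorem extends to forms whose components are finite measures, that is, to normal $m$-currents without boundary. Let $\mathcal A$ be the set of such closed forms $A$ which are supported in a closed ball of some radius $r>0$ and satisfy $|A|(B(x,s))\le(s/r)^m$ for all $x,s$. We give $\mathcal A$ the weak-$*$ topology.

\begin{cor}\label{cor_measures}
Every closed $k$-form $\Phi$ whose components are finite measures can be written as a weak-$*$ integral $\Phi=\int_{\mathcal A}A\,d\pi(A)$, where $\pi\ge0$ and $\pi(\mathcal A)\le C_0|\Phi|(\R^n)$.
\end{cor}

\begin{proof}
We first check that $\mathcal A$ is compact. Its elements have mass at most $1$. Let $A_j\in\mathcal A$, with centres $x_j$ and radii $r_j$, converge to $A$, and pass to a subsequence. If $r_j\to0$, then $A=0$ because the components of $A_j$ have integral zero. If $r_j\to\infty$, then $A=0$ by the growth condition. If $r_j$ has a finite positive limit, then either $|x_j|\to\infty$ and $A=0$, or the $x_j$ converge and the defining conditions pass to the limit. In all cases $A\in\mathcal A$.

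By Theorem \ref{thm_atoms}, $S_\varepsilon\Phi=\int A\,d\pi_\varepsilon(A)$ for discrete measures $\pi_\varepsilon\ge0$ of mass at most $C_0|\Phi|(\R^n)$. Take for $\pi$ a weak limit point of $\pi_\varepsilon$ as $\varepsilon\to0$.
\end{proof}

\begin{remark}\label{rem_DS}
The space $DS_\beta$ of Spector and Stolyarov \cite{SS} consists of the weak-$*$ limits of finite sums $\sum c_ia_i$ with $\sum|c_i|$ bounded. Here each $a_i$ is a measure with integral zero and mass at most $1$, supported in a cube $Q$, such that $t^{(n-\beta)/2}|e^{t\Delta}a_i|\le\ell(Q)^{-\beta}$ for all $t>0$. Summing the heat kernel over dyadic annuli shows that the components of our atoms are bounded multiples of such measures, with $\beta=n-k$. So the components of a closed $k$-form of finite mass lie in $DS_{n-k}$, with norm at most $C|\Phi|(\R^n)$. This is the case of the exterior derivative in the last open question of \cite[Section 1]{SSS}. We do not address the other operators covered by that question.
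\end{remark}

\subsection{Characterization of $d^k$ and the embedding of $bmo^{n-k}$}

\begin{proof}[Proof of Theorem \ref{thm_char}]
A smooth atom is a closed element of $\D^k(\R^n)$ with $\|A\|_1\le1$. Hence $[u]_{k,R}\le\|u\|_{D_k}\le\|u\|_{d^k}$. Together with \eqref{butaev}, which is also reproved in Section 4, this gives the lower bounds for $\|u\|_{d^k}$ and $\|u\|_{D_k}$.

For the upper bounds, we claim that if $\Psi\in\D^k(\R^n)$ is closed and vanishes outside a ball of radius $r$, then
\begin{equation}\label{closed_test}
|u(\psi_I)|\le C[u]_{k,2C_0r}\|\Psi\|_1.
\end{equation}
Write $\Psi=\sum c_jA_j$ as in Theorem \ref{thm_atoms}. The balls of the atoms lie in a fixed ball and have radii $r_j\le C_0r$. For $0<\varepsilon\le C_0r$, the series $S_\varepsilon\Psi=\sum c_jS_\varepsilon A_j$ converges in $\D^k(\R^n)$.

We have $\theta(S_\varepsilon A_j)\le r_j^{-m}$. We also have $\theta(S_\varepsilon A_j)\le C\varepsilon^{-m}$, because $\|S_\varepsilon A_j\|_1\le1$ and $\|S_\varepsilon A_j\|_\infty\le C\varepsilon^{-n}$. So $S_\varepsilon A_j$ is $C$ times a smooth atom on a ball of radius $r_j+\varepsilon$. Applying $u$ term by term and letting $\varepsilon\to0$, we get \eqref{closed_test}. In particular $\|u\|_{D_k}\le C[u]_{k,\infty}$.

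Now let $u\in bmo$ and let $\Phi\in\D^k(\R^n)$ be arbitrary. Put $r_0=1/(4C_0)$. Take a partition of unity $\{\chi_a\}$ made of lattice translates of a test function supported in a ball of radius $r_0$. Then $\sum_a\|\chi_a\Phi\|_{\Upsilon^1_k}\le C\|\Phi\|_{\Upsilon^1_k}$, so we may assume that $\Phi$ is supported in a ball $B$ of radius $r_0$. For a form $\Theta$ of any positive degree put
\[
H\Theta(x)=\int_0^{r_0}\!\!\int\eta(z)\,\iota_z\Theta(x+tz)\,dz\,dt.
\]
Cartan's formula $z\cdot\nabla=d\iota_z+\iota_zd$ gives
\[
\Phi=S_{r_0}\Phi-Hd\Phi-dH\Phi.
\]
By \eqref{log} and Fubini's theorem,
\[
\int|u|\big(|S_{r_0}\Phi|+|Hd\Phi|\big)\le C\|u\|_{bmo}\Big(\|\Phi\|_1+\|d\Phi\|_1\int_0^{r_0}\log\frac2t\,dt\Big).
\]
The remaining term $dH\Phi$ is a closed test form that vanishes outside $2B$. The same identity shows that $\|dH\Phi\|_1\le C\|\Phi\|_{\Upsilon^1_k}$. Applying \eqref{closed_test} to it with $r=2r_0$, we conclude that
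\[
|u(\phi_I)|\le C\big(\|u\|_{bmo}+[u]_{k,1}\big)\|\Phi\|_{\Upsilon^1_k}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor_emb}
If $0<\beta\le n-k$, then $\|u\|_{d^k}\le C\|u\|_{bmo^\beta}$ and $\|u\|_{D_k}\le C\|u\|_{\BMO^\beta}$.
\end{cor}

\begin{proof}
Let $A$ be a smooth atom on a ball $B$ of radius $r$. Then
\[
\int_{B(x,s)}|A|\le\min\{1,(s/r)^m\}\le(s/r)^\beta.
\]
Since $\int a_I=0$, inequality \eqref{frostman} gives, for every $c\in\R$,
\[
\Big|\int ua_I\Big|\le\int_B|u-c|\,|A|\le r^{-\beta}\int_B|u-c|\,d\Hc\beta.
\]
So $[u]_{k,1}\le\|u\|_{bmo^\beta}$ and $[u]_{k,\infty}\le\|u\|_{\BMO^\beta}$. Now use \eqref{bmo_beta} and Theorem \ref{thm_char}.
\end{proof}

\subsection{Examples and sharpness}
Write $x=(x',x'')\in\R^m\times\R^k$. We use one necessary and one sufficient condition. They are variants of the extension theorem \cite[Theorem 3.2]{VS2} and of the integration by parts in \cite[Proposition 4.3]{VS2}.

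\begin{lem}\label{lem_nec}
Let $u\in D_k\cap L^1_{loc}$ depend only on $x_1$ and $x''$ and be $2\pi$-periodic in $x_1$. Then $\bar u(x'')=\frac1{2\pi}\int_0^{2\pi}u\,dx_1$ belongs to $L^\infty(\R^k)$.
\end{lem}

\begin{proof}
Let $g\in\D(\R^k)$ have integral zero, so that $g\,dx''=d\gamma$ for some $\gamma\in\D^{k-1}(\R^k)$. Let $\zeta_R(x')=R^{-m}\zeta(x'/R)$, where $\zeta\in\D(\R^m)$, $\zeta\ge0$ and $\int\zeta=1$. The closed form
\[
d(\zeta_R\gamma)=\zeta_Rg\,dx''+d\zeta_R\wedge\gamma
\]
has $dx''$-component $\zeta_Rg$, and its $L^1$ norm tends to $\|g\|_1$ as $R\to\infty$. By periodicity, $\int u\zeta_Rg\to\int\bar ug$. Hence $|\int\bar ug|\le\|u\|_{D_k}\|g\|_1$. Taking for $g$ a difference of approximate identities, we see that the values of $\bar u$ at any two Lebesgue points differ by at most $2\|u\|_{D_k}$.
\end{proof}

\begin{lem}\label{lem_suff}
Let $u$ be smooth. Suppose that every set $J$ of $m$ indices contains an index $i$ for which there is a smooth function $g$ with $|g|+|dg-u\,dx^i|\le K$ on $\R^n$. Then $\|u\|_{d^k}\le CK$.
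\end{lem}

\begin{proof}
Given $\Phi\in\D^k(\R^n)$ and $I$, let $J$ be the complement of $I$, choose $i$ and $g$, and put $J'=J\setminus\{i\}$. By Stokes' theorem,
\[
\pm\int u\phi_I=\int(u\,dx^i-dg)\wedge dx^{J'}\wedge\Phi\pm\int g\,dx^{J'}\wedge d\Phi.\qedhere
\]
\end{proof}

\begin{example}\label{ex_log}
\emph{If $m<\beta\le n$, then $u(x)=\log^+(1/|x''|)$ belongs to $bmo^\beta$ and to $\BMO^\beta$, but not to $D_k$.}

The last assertion follows from Lemma \ref{lem_nec}. Let $B=B(y,r)$ and $0<s\le3r$. The set $B\cap\{|x''|<s\}$ is covered by $C(r/s)^m$ balls of radius $s$, so
\begin{equation}\label{tube}
\Hc\beta(B\cap\{|x''|<s\})\le Cr^ms^{\beta-m}.
\end{equation}
Hence the plane $\{x''=0\}$ has zero content, $u$ is quasicontinuous, and $\int_Bu\,d\Hc\beta\le C$ when $r=1$.

Let $w=\log(1/|x''|)$. If $|y''|\ge2r$, then $w$ varies by at most $\log3$ on $B$. If $|y''|<2r$, then $w+\log(3r)>0$ on $B$, and \eqref{tube} gives
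\[
\int_B|w+\log(3r)|\,d\Hc\beta\le Cr^\beta\int_0^\infty e^{-(\beta-m)t}\,dt.
\]
Since $u=w^+$, we get $\operatorname{osc}_\beta(u,B)\le\operatorname{osc}_\beta(w,B)\le C$ for all $B$.
\end{example}

\begin{example}\label{ex_cantor}
\emph{There is $u\in d^{n-1}$ which has no representative in $bmo^\beta$ or in $\BMO^\beta$ for any $\beta<n$.}

Fix a closed cube $Q_0\subset B(0,1)$ and an integer $q\ge2$. The children of a cube $Q$ are obtained by dividing the concentric cube $\frac12Q$ into $q^n$ equal cubes. Starting from $Q_0$, we get in generation $j$ exactly $q^{nj}$ cubes of side $\ell_j=(2q)^{-j}\ell(Q_0)$. Their union $K_j$ has measure $2^{-nj}|Q_0|$.

Let $0\le\psi\le1$ be a test function supported in the interior of $Q_0$ and equal to $1$ on $\frac12Q_0$. Let $\psi_Q$ be its rescaled copy on $Q$, and let $u_q=\sum_Q\psi_Q$, the sum being over all generations. Then $\|u_q\|_1\le C$ and $u_q\ge j$ on $K_j$.

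For a sum $v=\sum\psi_Q$ over finitely many generations and an index $i$, put $g=\sum(x_i-c_{Q,i})\psi_Q$, where $c_Q$ is the centre of $Q$. Then $|g|\le\sum_j\ell_j\le C$. Also
\[
|dg-v\,dx^i|=\Big|\sum(x_i-c_{Q,i})\,d\psi_Q\Big|\le C,
\]
because the sets $\operatorname{int}Q\setminus\frac12Q$ are disjoint. By Lemma \ref{lem_suff} and passage to the limit, $\|u_q\|_{d^{n-1}}\le C$ uniformly in $q$. Hence $u=\sum_{q\ge2}2^{-q}u_q$ belongs to $d^{n-1}$.

Given $\beta<n$, choose $q$ with $\beta_q:=n\log q/\log(2q)\ge\beta$. Let $\nu_j$ be normalized Lebesgue measure on $K_j$. A cube of generation $i\le j$ has $\nu_j$-measure $(\ell_i/\ell_0)^{\beta_q}$, and a ball of radius at most $\ell_i$ meets at most $C$ such cubes. The density of $\nu_j$ is at most $C\ell_j^{\beta_q-n}$. It follows that
\[
\nu_j(B(x,s))\le C_q\min\{1,s^{\beta_q}\}\le C_qs^\beta
\]
for all $x,s,j$. If $\tilde u=u$ almost everywhere and $c\in\R$, then by \eqref{frostman}
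\[
C_q\int_{B(0,1)}|\tilde u-c|\,d\Hc\beta\ge\int|u-c|\,d\nu_j\ge2^{-q}j-|c|
\]
for every $j$. So the integral on the left is infinite.
\end{example}

\begin{proof}[Proof of Theorem \ref{main_thm}]
The inequalities and the inclusions follow from Corollary \ref{cor_emb}, from \eqref{butaev}, and from its homogeneous version $\|u\|_{\BMO}\le C\|u\|_{D_k}$ in \cite{VS2}. Since $d^{n-1}\subset d^k\subset D_k$, Example \ref{ex_log} excludes $\beta>n-k$ in (i), and Example \ref{ex_cantor} excludes $\beta<n$ in (ii), in both settings.
\end{proof}

The space $bmo^{n-k}$ is stable under $u\mapsto|u|$, and by \eqref{frostman} it controls mean oscillation on $(n-k)$-planes. The next example shows that $d^k$ has neither property. So the dimension $n-k+1$ in the trace theorem of \cite{VS2} cannot be lowered.

\begin{example}\label{ex_lac}
\emph{There is $u\in d^k$ with $|u|\notin D_k$. There is also a sequence of test functions, bounded in $d^k$, whose restrictions to $\R^m\times\{0\}$ are unbounded in $\BMO(\R^m)$.}

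Let $\chi\in\D(\R^k)$ satisfy $0\le\chi\le1$, with $\chi=1$ for $|x''|\le\frac12$ and $\chi=0$ for $|x''|\ge1$. Put
\[
u_N(x)=\sum_{j=1}^N\cos(2^jx_1)\chi(2^jx'').
\]
Every set of $m$ indices contains either $1$ or some $i>m$. For $i=1$ take
\[
g=\sum_{j=1}^N2^{-j}\sin(2^jx_1)\chi(2^jx'').
\]
Then $|g|\le1$, and $dg-u_N\,dx^1$ is a sum of uniformly bounded forms that live on disjoint shells. For $i>m$ take $g=x_iu_N$. Then
\[
|g|+|dg-u_N\,dx^i|\le C\sum_{j:\ 2^j|x''|<1}2^j|x''|\le C.
\]
By Lemma \ref{lem_suff}, $\|u_N\|_{d^k}\le C$. Since $|u_N|\le\log_2^+(1/|x''|)$, the $u_N$ converge in $L^1_{loc}$ to a function $u\in d^k$.

The $L^1$ and $L^2$ norms on $[0,2\pi]$ of a lacunary sum $\sum b_j\cos(2^jx_1)$ are comparable, with absolute constants \cite[Chapter V, \S8]{Zy}. Hence $\int_0^{2\pi}|u|\,dx_1\ge c\sqrt N$ whenever $0<|x''|\le2^{-N-1}$. By Lemma \ref{lem_nec}, $|u|\notin D_k$.

Finally, let $\zeta\in\D(\R^n)$ equal $1$ on $[0,2\pi]^m\times\{0\}$. Multiplication by $\zeta$ is bounded for the norm of $\Upsilon^1_k$, so the functions $\zeta u_N$ are bounded in $d^k$. Their restrictions have mean oscillation at least $c\sqrt N$ on $[0,2\pi]^m$.
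\end{example}

\subsection{Application to Sobolev--Morrey spaces and Riesz potentials}

\begin{proof}[Proof of Theorem \ref{thm_morrey}]
\emph{Sufficiency.} If $l\ge k$, then $X^{l,p}\subset X^{k,1}$. So it is enough to treat the cases $(l,p)=(k,1)$ and $l<k<lp$. In both cases,
\begin{equation}\label{mazya}
\int|v|\,d\nu\le C\|\nabla^lv\|_p
\end{equation}
for all $v\in\D(B(0,2))$ and all measures $\nu\ge0$ on $B(0,2)$ with $\nu(B(x,s))\le s^{n-k}$ for all $x,s$.

For $(l,p)=(k,1)$, this is Maz'ya's trace inequality \cite[\S1.4]{Ma}. For $l<k<lp$, put $h_j(y)=\nu(B(y,2^{-j}))$. Then $\|h_j\|_\infty\le2^{-jm}$ and $\|h_j\|_1\le C2^{-jn}$, so $\|h_j\|_{p'}\le C2^{-j(n-k/p)}$. Since $|v|\le CI_l|\nabla^lv|$,
\[
\int|v|\,d\nu\le C\sum_{j\ge-2}2^{j(n-l)}\int|\nabla^lv|\,h_j\le C\|\nabla^lv\|_p\sum_{j\ge-2}2^{j(k/p-l)},
\]
and \eqref{mazya} follows. If $\nu$ has a bounded density, \eqref{mazya} extends to $v\in W^{l,p}_0(B(0,2))$.

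Let $A$ be a smooth atom on $B(x_0,r)$, with $r\le1$. Put $w(y)=u(x_0+ry)-c$, where $c$ is the mean of $u$ on $B(x_0,2r)$. By the Poincar\'e inequality, $\|w\|_{W^{l,p}(B(0,2))}\le C\|u\|_{X^{l,p}}$. Apply \eqref{mazya} to $d\nu=r^n|A(x_0+ry)|\,dy$ and $v=\zeta w$, where $\zeta\in\D(B(0,2))$ is fixed and equals $1$ on $B(0,1)$. We get
\[
\Big|\int ua_I\Big|\le\int|u-c|\,|A|\le C\|u\|_{X^{l,p}}.
\]
Since also $\|u\|_{bmo}\le C\|u\|_{X^{l,p}}$, Theorem \ref{thm_char} gives the embedding.

\emph{Necessity.} In the remaining cases $lp\le k$ and $l<k$. With $\chi$ as in Example \ref{ex_lac}, let $v(x'')=\chi(x'')\log\log(e/|x''|)$. For $1\le i\le l$ and $|x''|<1$,
\[
|\nabla^iv(x'')|\le\frac{C}{|x''|^i\log(e/|x''|)}.
\]
Hence $\nabla^iv\in L^{k/i}(\R^k)$, because $k/i>1$. Put $u(x)=v(x'')$. As $p\le k/i$, H\"older's inequality gives
\[
r(B)^{i-n/p}\|\nabla^iu\|_{L^p(B)}\le C\|\nabla^iv\|_{L^{k/i}(\R^k)}
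\]
for every ball $B$. So $u\in X^{l,p}$, while $u\notin D_k$ by Lemma \ref{lem_nec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_trace}]
\emph{Sufficiency.} Let $\alpha>k$ and $\nu(B(x,r))\le r^{n-\alpha}$. As in \cite{RSS,SS}, we first check that $\int|I_\alpha A|\,d\nu\le C$ for an atom $A$. By translation and scaling, we may assume that its ball is $B(0,1)$. For $|x|<2$,
\[
|I_\alpha A(x)|\le C\sum_{j\ge-2}2^{j(n-\alpha)}2^{-jm}\le C.
\]
For $|x|\ge2$ we have $|I_\alpha A(x)|\le C|x|^{\alpha-n-1}$, since the components of $A$ have integral zero. Summing over dyadic annuli proves the bound.

Now write $\Phi=\sum c_jA_j$ as in Theorem \ref{thm_atoms}. The operator $S_\varepsilon I_\alpha$ has a bounded kernel, so $S_\varepsilon I_\alpha\Phi=\sum c_jS_\varepsilon I_\alpha A_j$ at every point. The translates of $\nu$ satisfy the same growth condition as $\nu$, so $\int|S_\varepsilon I_\alpha\Phi|\,d\nu\le C\|\Phi\|_1$. Letting $\varepsilon\to0$ and using Fatou's lemma, we obtain \eqref{trace}.

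\emph{Necessity.} Let $\alpha\le k$. On $\R^k$, let $\sigma=\mathbf 1_{\{|x''|<1\}}|x''|^{-\alpha}dx''$ if $\alpha<k$, and let $\sigma=\delta_0$ if $\alpha=k$. The measures $\nu_R=\mathbf 1_{\{|x'|<R\}}dx'\otimes\sigma$ satisfy $\nu_R(B(x,r))\le Cr^{n-\alpha}$. If \eqref{trace} held, then by Fubini's theorem the functions $I_\alpha\nu_R$ would be bounded in $D_k$.

If $\alpha<k$, these functions increase, as $R\to\infty$, to the locally integrable function $c\int|x''-y''|^{\alpha-k}d\sigma(y'')$, with $c>0$. This function tends to infinity as $x''\to0$. If $\alpha=k$, let $\omega$ be the area of the unit sphere of $\R^m$. Uniformly for bounded $x$ with $x''\ne0$,
\[
I_k\nu_R(x)=\omega\int_0^{R/|x''|}\frac{s^{m-1}\,ds}{(1+s^2)^{m/2}}+o(1)=\omega\log\frac1{|x''|}+c_R+o(1),
\]
where $c_R$ is a constant, and constants have zero $D_k$ seminorm. In both cases we obtain an essentially unbounded function of $x''$ that belongs to $D_k$. This contradicts Lemma \ref{lem_nec}.
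\end{proof}

\section{$d^k$ spaces on domains and Riemannian manifolds}

Let $\Omega\subset\R^n$ be any open set. Following \cite{Bu}, define $d^k(\Omega)$ by using only forms $\Phi\in\D^k(\Omega)$ in Definition \ref{def_dk}, and define $bmo_r(\Omega)$ by using only cubes $Q\subset\Omega$ in the $bmo$ norm. Let $bmo^{n-k}|_\Omega$ be the space of restrictions of $bmo^{n-k}$ functions to $\Omega$, with the quotient norm.

\begin{theorem}\label{thm_domains}
For every open set $\Omega\subset\R^n$ and $1\le k\le n-1$,
\[
bmo^{n-k}|_\Omega\subset d^k(\Omega)\subset bmo_r(\Omega),
\]
and the norms of both embeddings are bounded in terms of $n$ alone.
\end{theorem}

As in \cite{Bu}, the second embedding comes from the divergence equation. We solve it on cubes only, so the boundary of $\Omega$ plays no role.

\begin{lem}[Bogovskii; see {\cite[Section III.3]{Ga}}]\label{lem_bog}
Let $Q$ be an open cube and let $g\in\D(Q)$ have integral zero. There is $F\in\D(Q;\R^n)$ with $\operatorname{div}F=g$ and $\|\nabla F\|_2\le C(n)\|g\|_2$.
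\end{lem}

\begin{proof}[Proof of Theorem \ref{thm_domains}]
Restriction to $\Omega$ does not increase the $d^k$ norm, so the first embedding follows from Corollary \ref{cor_emb}.

For the second, by monotonicity in $k$ we may assume that $k=1$ and $\|u\|_{d^1(\Omega)}\le1$. Let $Q\subset\Omega$ be an open cube. Let $\psi_Q\in\D(Q)$ be a translate and dilate of a fixed bump function, normalized so that $\int\psi_Q=1$, and put $c_Q=u(\psi_Q)$.

For $f\in\D(Q)$, the function $g=f-(\int f)\psi_Q$ has integral zero and satisfies $\|g\|_2\le C\|f\|_2$. Take $F$ from Lemma \ref{lem_bog}. Since $\partial_iF_i$ is a component of the closed form $dF_i$,
\[
|(u-c_Q)(f)|=|u(g)|\le\sum_i\|dF_i\|_1\le C|Q|^{1/2}\|f\|_2.
\]
So $u\in L^2(Q)$ and $|Q|^{-1}\int_Q|u-c_Q|\le C$. If $\ell(Q)\ge1$, then in addition $|c_Q|\le\|\psi_Q\,dx^1\|_{\Upsilon^1_1}\le C$. These two bounds give $\|u\|_{bmo_r(\Omega)}\le C$.
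\end{proof}

Finally, let $M$ be an $n$-dimensional Riemannian manifold with bounded geometry. Let $\{\psi_j\}$ be a tame partition of unity subordinate to geodesic balls with centres $p_j$, as in \cite[Section 5]{Bu}. For $X=d^k$ and $X=bmo$, the space $X(M)$ is defined there by the norm $\sum_j\|(\psi_ju)\circ\exp_{p_j}\|_X$. Define $bmo^\beta(M)$ in the same way. Applying Theorem \ref{main_thm} in each chart gives the following.

\begin{cor}
For $1\le k\le n-1$, there are continuous embeddings
\[
bmo^{n-k}(M)\subset d^k(M)\subset bmo(M).
\]
\end{cor}

\end{document}
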